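\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{note}{Note}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PML}{\mathcal{PML}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\Ad}{Ad}
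\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Pseudo-Anosov dynamics on complex character varieties]{Entropy and periodic points for pseudo-Anosov mapping classes on complex character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pseudo-Anosov mapping class of a closed surface acts on the $\PSL_2\CC$ character variety by a polynomial automorphism. We show that if its pair of invariant laminations lies in a certain open set of full measure, then the middle dynamical degree $\delta$ of this automorphism is strictly larger than all the others. The same holds for random mapping classes and for asymptotically all closed Teichm\"uller geodesics. We deduce that the action has an ergodic hyperbolic measure of maximal entropy $\log\delta$, and that its saddle periodic points are Zariski dense and have growth rate $\delta$. In particular, the Hamiltonian flows that realize the action on Teichm\"uller space have no counterpart on any Zariski open set of characters. The main ingredient is a rigidity statement for degenerating Lagrangian subvarieties of an algebraic torus.
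\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $S$ be a closed oriented surface of genus $g\ge2$, and put $d=3g-3$. Let $\varphi\in\Mod(S)$ be pseudo-Anosov, with stretch factor $\Lambda$ and attracting and repelling laminations $[\mu_\pm]\in\PML(S)$. Farre \cite{Farre} showed that a bounded power of $\varphi$ acts on the Teichm\"uller space $\T(S)$ as the time one map of an explicit Hamiltonian flow. The motivation for that work was the action of $\varphi$ on the complexification of $\T(S)$, namely the component $\X$ of the $\PSL_2\CC$ character variety that contains it. That action is the subject of this paper.

The variety $\X$ is affine of dimension $2d$, and the Zariski dense representations form a smooth invariant Zariski open subset $\X^\circ$. The basic invariants of an automorphism of $\X$ are its \emph{dynamical degrees}
\[\delta_k(\varphi)=\lim_{n\to\infty}\big((\varphi^n)^*L^k\cdot L^{2d-k}\big)^{1/n},\qquad 0\le k\le 2d,\]
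where $L$ is an ample class on a smooth compactification of $\X^\circ$. One calls $\varphi$ \emph{cohomologically hyperbolic} if one $\delta_k$ is strictly larger than all the others. A fixed point of $\varphi^n$ in $\X^\circ$ is a \emph{saddle} if the derivative of $\varphi^n$ there has no eigenvalue of modulus one.

\begin{theorem}\label{thm:main}
There is an open $\Mod(S)$-invariant set $\cU\subset\PML(S)\times\PML(S)$ of full Lebesgue measure such that every pseudo-Anosov $\varphi$ with $([\mu_+],[\mu_-])\in\cU$ has the following properties.
\begin{enumerate}
\item It is cohomologically hyperbolic: $\delta_d(\varphi)>\delta_k(\varphi)$ for all $k\ne d$.
\item It preserves an ergodic probability measure $\nu$ on $\X^\circ$ of entropy $\log\delta_d(\varphi)$, and no invariant probability measure on $\X^\circ$ has larger entropy. The measure $\nu$ has $d$ positive and $d$ negative Lyapunov exponents, and it gives no mass to proper subvarieties defined over $\overline\QQ$.
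\item Its saddle periodic points are Zariski dense in $\X$, and their closure contains $\supp\nu$. The number $s_n$ of saddles fixed by $\varphi^n$ satisfies
\[\limsup_{n\to\infty}\frac1n\log s_n=\log\delta_d(\varphi).\]
\end{enumerate}
Moreover, (2) and (3) hold for every pseudo-Anosov mapping class that satisfies (1).
\end{theorem}

The set $\cU$ comes from twisting. For a pants decomposition $P=P_1\cup\dots\cup P_d$, let $\cO_P\subset\PML(S)$ be the open set of laminations that have positive intersection number with every $P_j$. For $\mathbf n\in\ZZ^d$, let $T^{\mathbf n}=\prod T_{P_j}^{n_j}$ be the corresponding product of Dehn twists.

\begin{theorem}\label{thm:generic}
Properties (1)--(3) hold in each of the following situations.
\begin{enumerate}
\item[(a)] For every pseudo-Anosov $T^{\mathbf n}\psi$ such that $[\psi P]$ and $[\psi^{-1}P]$ lie in a compact set $K\subset\cO_P$ and all $|n_j|\ge N$, where $N$ depends only on $P$ and $K$.
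\item[(b)] With probability tending to one, for the $n$th step of any random walk on $\Mod(S)$ whose support generates $\Mod(S)$ as a semigroup.
\item[(c)] For a proportion tending to one, as $R\to\infty$, of the closed Teichm\"uller geodesics in moduli space of length at most $R$.
\end{enumerate}
\end{theorem}

For \emph{every} pseudo-Anosov mapping class, the number $\delta_d$ has an enumerative meaning. Given pants decompositions $P$ and $Q$, let $\cN(P,Q)$ be the number of points of $\X$ at which the squared traces of the $2d$ curves of $P$ and $Q$ take prescribed generic values.

\begin{theorem}\label{thm:all}
For every pseudo-Anosov $\varphi$ and every pants decomposition $P$,
\[\max_k\delta_k(\varphi)=\delta_d(\varphi)=\lim_{n\to\infty}\cN(P,\varphi^nP)^{1/n},\qquad\text{and}\qquad \Lambda\le\delta_d(\varphi)\le\Lambda^d.\]
\end{theorem}

For the once-punctured torus and the four-punctured sphere, the relative character varieties are cubic surfaces, and the picture in Theorem \ref{thm:main} is due to Iwasaki--Uehara \cite{IU}, Cantat--Loray \cite{CL} and Cantat \cite{Cantat}. There it holds for all pseudo-Anosov classes, with entropy $\log\Lambda$. In dimension two, (1) only requires $\delta_1>1$, and the rest is deduced from the theory of birational maps of surfaces. For larger surfaces, the growth of $\delta_1$ was studied by Hadari \cite{Hadari} and Ishibashi--Kano \cite{IK}, and Kapovich \cite{Kapovich} showed that the hyperbolic structure on the mapping torus gives saddle fixed points. As far as we know, none of (1)--(3) had been established for any mapping class of a closed surface. Note that (1) forces the entropy to be strictly larger than $\log\delta_1=\log\Lambda$.

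Guedj \cite{Guedj} conjectured that a cohomologically hyperbolic rational map has entropy $\log\max_k\delta_k$. De Th\'elin and Vigny \cite{DV} obtained measures with this entropy under a convergence hypothesis near the indeterminacy set, which we are unable to check here. We use heights instead, following an idea that Jonsson and Reschke \cite{JR} introduced for surface maps. Given (1), the Zariski density of periodic points, without the saddle property or the count, is also a consequence of a theorem of Xie \cite{Xie}.

Periodic points of $\varphi$ come from representations of the mapping tori $M_n$ of $\varphi^n$, which are the cyclic covers of the hyperbolic $3$-manifold $M_1$.

\begin{corollary}\label{cor:covers}
Suppose that the pseudo-Anosov class $\varphi$ satisfies (1). Let $r_n$ be the number of conjugacy classes of representations $\rho:\pi_1(M_n)\to\PSL_2\CC$ with $H^1(M_n;\Ad\rho)=0$ whose restriction to the fiber lies in $\X^\circ$. Then $\limsup\frac1n\log r_n=\log\delta_d(\varphi)$. As $n$ varies, these restrictions form a Zariski dense subset of $\X$.
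\end{corollary}

Farre raises the possibility that $\varphi$ is generated by a Hamiltonian flow on a suitable invariant open set of complex characters \cite[\S1.2]{Farre}. The next statement limits the candidates.

\begin{corollary}\label{cor:flow}
Suppose that the pseudo-Anosov class $\varphi$ satisfies (1). Let $W\subset\X$ be a non-empty open set that either meets $\supp\nu$ or is Zariski open. Then no non-trivial power of $\varphi$ is the time one map of a continuous flow on $W$.
\end{corollary}

\subsection{Motivation and questions}
It helps to think of $\varphi=T^{\mathbf n}\psi$ as a twist map whose action variables are the lengths of the curves of $P$. The Fenchel--Nielsen twists before and after $T^{\mathbf n}$ differ by large multiples of these lengths. If the lengths at two consecutive times control the twists, then the lengths at time $0$ must be much smaller than those at time $1$ or those at time $-1$. We make sense of this when size means the degree of a divisor. The resulting convexity gives the gap between dynamical degrees, and its arithmetic version keeps orbits from escaping to infinity. The difficulty is to make the control uniform in $\psi$, and this is where Wolpert's formula for the symplectic form is used.

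We do not prove that \emph{every} pseudo-Anosov class is cohomologically hyperbolic, although we expect this to be true. Our method needs large twisting about a whole pants decomposition. It would also be interesting to know whether $\nu$ is mixing, whether it is the only measure of maximal entropy, and whether its support contains Kapovich's fixed points.

\subsection{Outline of the paper}
In \S\ref{sec:prelim} we set up intersection theory for Fenchel--Nielsen coordinates. Section \ref{sec:lag} contains the rigidity statement for Lagrangian subvarieties, which is the main technical ingredient. We apply it in \S\ref{sec:pants} to prove a uniform transversality estimate for pants decompositions, and Theorem \ref{thm:all}. Property (1) is established in \S\ref{sec:gap}, in all the cases of Theorems \ref{thm:main} and \ref{thm:generic}. The invariant measure is constructed in \S\ref{sec:measure}. In \S\ref{sec:periodic} we show that (1) implies (2) and (3), and we prove the corollaries.

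\section{Preliminaries on degrees and Fenchel--Nielsen coordinates}\label{sec:prelim}

The exponentials of the Fenchel--Nielsen coordinates are algebraic functions on $\X$. In this section we attach divisor classes to such functions and collect the inequalities that we need.

\begin{note}[Constants]
The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $S$, $P$ and any other data that have been fixed, but never on a varying iterate or mapping class.
\end{note}

\subsection{The character variety}
The variety $\X$ is the quotient of $\Hom(\pi_1S,\SL_2\CC)/\!/\SL_2\CC$ by the finite group $H^1(S;\ZZ/2)$. It is irreducible of dimension $2d$ \cite{RBC}, and $\X^\circ$ is smooth with tangent spaces $H^1(S;\Ad\rho)$ \cite{Goldman}. The varieties $\X$ and $\X^\circ$ and the action of $\Mod(S)$ are defined over $\QQ$. Regular functions on $\X$ are polynomials in traces.

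Since $\T(S)$ is Zariski dense, $\CC(\X)$ embeds in the field of quotients of complex valued real analytic functions on $\T(S)$. Let $\KK$ be the algebraic closure of $\CC(\X)$ in that field. It contains $t_\gamma=2\cosh(\ell_\gamma/2)$ for every closed curve $\gamma$, and $t_\gamma^2\in\QQ[\X]$. A mapping class acts on $\KK$ by $\psi F=F\circ\psi^{-1}$, so that $\psi t_\gamma=t_{\psi\gamma}$.

\subsection{Divisor classes}
A \emph{model} is a smooth projective variety $Y$ whose function field is a finite extension of $\CC(\X)$ inside $\KK$. Any two models are dominated by a third. A \emph{class} is a real divisor class on a model, up to numerical equivalence, identified with its pullbacks. Being nef, big or pseudoeffective does not depend on the model. The intersection number of $2d$ classes is computed on a common model $Y$ and divided by $[\CC(Y):\CC(\X)]$. The group $\Mod(S)$ acts on classes and preserves all of these notions.

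We write $A\le B$ if $B-A$ is pseudoeffective. A \emph{test curve} $\Gamma$ is a positive multiple of a product of $2d-1$ nef classes. If $A\le B$, then $A\cdot\Gamma\le B\cdot\Gamma$. If $B$ is big, every class is bounded above by a multiple of $B$.

For $F\in\KK^*$, let $h(F)$ be the class of the polar divisor of $F$ on a model where $F$ is a morphism to $\mathbb P^1$. It is base point free, and
\[h(F)^2=0,\qquad h(F^k)=|k|\,h(F),\qquad h(FG)\le h(F)+h(G).\]
If $F$ is a polynomial of degree $k$ in $F_1,\dots,F_l$, then $h(F)\le k\sum h(F_i)$. For a transcendence basis,
\begin{equation}\label{eq:degree}
h(F_1)\cdots h(F_{2d})=[\CC(Y):\CC(F_1,\dots,F_{2d})]\big/[\CC(Y):\CC(\X)]>0,
\end{equation}
so that $\sum h(F_i)$ is big. Given a test curve $\Gamma$ and a tuple $\xi\in(\KK^*)^n$, the function $u\mapsto h(\xi^u)\cdot\Gamma$ on $\ZZ^n$ extends to a seminorm on $\RR^n$. Here $\xi^u=\prod\xi_i^{u_i}$.

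We use two standard inequalities \cite[\S1.6 and Theorem 2.2.15]{Laz}. The Hodge index theorem says that for any class $A$, any nef class $B$ and any product $\Omega$ of $2d-2$ nef classes,
\begin{equation}\label{eq:hodge}
(A^2\Omega)(B^2\Omega)\le(AB\Omega)^2.
\end{equation}
Siu's inequality says that if $A$ is nef and $B$ is big and nef, then
\begin{equation}\label{eq:siu}
A\le 2d\,\frac{AB^{2d-1}}{B^{2d}}\,B.
\end{equation}
As in \cite{Dang}, one can apply it on a complete intersection and pass to the limit from ample classes. This gives, for nef $A,B$ and products $\Omega,\Omega'$ of $2d-k$ and $k-1$ nef classes,
\begin{equation}\label{eq:siu2}
(B^k\Omega)(A\Omega'\Omega)\le k\,(AB^{k-1}\Omega)(B\Omega'\Omega).
\end{equation}
Use \eqref{eq:siu2} successively with $\Omega=A^{j-1},A^{j-2},\dots,1$. For big and nef $A,B$ and a product $\Theta$ of $2d-j$ nef classes, the result is
\begin{equation}\label{eq:siu3}
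(B^{2d})(A^j\Theta)\le(2d)^j\,(A^jB^{2d-j})(B^j\Theta).
\end{equation}

\subsection{Fenchel--Nielsen coordinates}
Fix a pants decomposition $P$. Let $\ell_j,\tau_j$ be its length and twist coordinates, the twists being signed distances between feet of seams. Put
\[x_j=e^{\ell_j/2},\qquad y_j=e^{\tau_j/2}.\]
The multi-twist $T^{\mathbf n}$ fixes $x_j$ and sends $y_j$ to $y_jx_j^{\pm n_j}$. By Wolpert's formula \cite{Wolpert}, the form $\sum d\log x_j\wedge d\log y_j$ is a multiple of the Weil--Petersson form, so it is $\Mod(S)$-invariant.

For a multi-curve $Q$, let $t_Q$ be the product of the $t_\gamma$ over the components $\gamma$ of $Q$.

\begin{lemma}\label{lem:box}
Let $Q$ be a closed curve or a multi-curve, and $q_j=i(Q,P_j)$. Then $t_Q$ is a Laurent polynomial in $y$ whose coefficients are algebraic over $\CC(x)$. Its exponents lie in the box $\prod[-q_j,q_j]$, and every vertex of the box occurs.
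\end{lemma}

\begin{proof}
It suffices to treat one closed geodesic $\gamma$. The holonomy of each pair of pants is algebraic over $\CC(x)$, which settles the case where $\gamma$ does not cross $P$. Otherwise, join consecutive lifts of pants curves crossed by the axis of $\gamma$ by their common perpendiculars. This gives
\[t_\gamma=\tr\prod_l\begin{pmatrix}e^{a_l/2}&0\\0&e^{-a_l/2}\end{pmatrix}\begin{pmatrix}\cosh(b_l/2)&\sinh(b_l/2)\\ \sinh(b_l/2)&\cosh(b_l/2)\end{pmatrix},\]
with one factor for each crossing. Here $b_l>0$ is the length of a perpendicular, and $a_l$ is the signed distance between two feet on a lift of some $P_j$. The functions $e^{b_l/2}$ and $e^{a_l/2}y_j^{\mp1}$ are algebraic over $\CC(x)$. Each vertex of the box comes from exactly one term of the expanded trace, and that term is non-zero.
\end{proof}

It follows that $x,y$ is a transcendence basis of $\KK$. Define nef classes
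\[\Pi=\sum_jh(x_j),\qquad H=\Pi+\sum_jh(y_j).\]
Then $\Pi^{d+1}=0$ and $H$ is big. Any two big and nef classes are comparable, so
\[\delta_k(\varphi)=\lim_{n\to\infty}\deg_k(\varphi^n)^{1/n},\qquad\text{where}\quad\deg_k(\varphi)=(\varphi^{-1}H)^k\cdot H^{2d-k}=H^k\cdot(\varphi H)^{2d-k}.\]
These limits exist, and $k\mapsto\log\delta_k$ is concave \cite{DS,Dang}.

The functions $y_j$ are positive, so their rational powers lie in $\KK$. Fix a base point $Z_0\in\T(S)$.

\begin{lemma}\label{lem:width}
Let $Q$ be a closed curve or a multi-curve.
\begin{enumerate}
\item We have $h(t_Q)\le C\,\ell_Q(Z_0)\,H$.
\item For $b\in\QQ^d$ with $b_1=1$, put $\Gamma_b=\prod_jh(x_j)\prod_{j\ge2}h(y_jy_1^{-b_j})$. Then $h(t_Q)\cdot\Gamma_b\ge c\,i(Q,P_1)$.
\end{enumerate}
The constants do not depend on $Q$ or $b$.
\end{lemma}

\begin{proof}
Normalize the holonomy so that the generators of $\pi_1S$ have matrix entries in $\KK$. Then $t_\gamma$ is a polynomial in these entries, of degree at most the word length of $\gamma$. This gives (1).

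Intersecting with $\Gamma_b$ counts poles on the generic fiber of the map $(x,\,y_jy_1^{-b_j})_{j\ge2}$. On that fiber, $t_Q$ is a Laurent polynomial in a root of $y_1$ with locally constant coefficients. By Lemma \ref{lem:box} its top exponent is $\sum|b_j|q_j\ge q_1$. No cancellation occurs, since the $y_jy_1^{-b_j}$ are algebraically independent over $\CC(x)$. Hence $h(t_Q)\cdot\Gamma_b\ge q_1\,h(y_1)\cdot\Gamma_b$. Applying \eqref{eq:degree} with a root of $y_1$ in place of $y_1$ shows that $h(y_1)\cdot\Gamma_b=\prod h(x_j)h(y_j)$ for every $b$.
\end{proof}

\section{Degenerations of Lagrangian subvarieties}\label{sec:lag}

In this section, $\xi$ and $\eta$ are $n$-tuples of non-zero rational functions satisfying
\begin{equation}\label{eq:lag}
\sum_{i=1}^nd\log\xi_i\wedge d\log\eta_i=0,
\end{equation}
and we put $A=\sum h(\xi_i)$ and $B=\sum h(\eta_i)$. If a Lagrangian subvariety of $(\CC^*)^{2n}$ does not dominate the $\xi$-torus, then its fibers are unions of cosets of subtori. Proposition \ref{prop:straight} is an asymptotic form of this fact, with no bound on the degree of the subvariety.

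\subsection{Toric classes}
By a \emph{PL function} we mean a continuous function $\alpha:\RR^n\to\RR$ that is linear, with rational coefficients, on each cone of a complete rational fan. Blow up until $\xi$ defines a morphism to the toric variety of that fan, and put
\[\alpha(\xi)=\sum_E\alpha(\ord_E\xi)\,E,\]
where $E$ ranges over prime divisors. This is the pullback of a toric $\QQ$-Cartier divisor. It is therefore compatible with further pullback and with restriction to general subvarieties.

The class $\alpha(\xi)$ depends linearly on $\alpha$. It is effective if $\alpha\ge0$, nef if $\alpha$ is convex, and zero if $\alpha$ is linear. For $\alpha=\max(0,\langle u,\cdot\rangle)$ it equals $h(\xi^u)$. Every PL function is a difference of convex ones. Thus $\alpha(\xi)$ is a difference of two nef classes bounded by $CA$, with $C$ depending only on $\alpha$.

\subsection{Isotropic surfaces}
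We begin with an estimate in dimension two. Formula \eqref{eq:laplace} below is a form of the tropical Laplacian studied by Babaee and Huh \cite{BH}.

\begin{lemma}\label{lem:surface}
Let $\alpha,\beta$ be PL functions such that $\langle p,q\rangle\ne0$ for all non-zero $p\in\supp\alpha$ and $q\in\supp\beta$. There is $C=C(\alpha,\beta)$ such that whenever \eqref{eq:lag} holds on a smooth projective surface,
\[|\alpha(\xi)\cdot\beta(\eta)|\le C\,(t\,A^2+t^{-1}B^2)\qquad\text{for all }t>0.\]
\end{lemma}

\begin{proof}
We may assume that the zeros and poles of $\xi$ and $\eta$ lie on a divisor with simple normal crossings. For a component $E$, put
\[w_E=(t^{1/2}\ord_E\xi,\ t^{-1/2}\ord_E\eta)\in\RR^n\times\RR^n.\]
To each crossing of $E$ and $E'$ with $w_E,w_{E'}$ linearly independent, attach the arc of the unit sphere that joins their directions. Give this arc the measure $|w_E\wedge w_{E'}|$ times arclength, and let $m$ be the resulting measure on the disjoint union of the arcs. Blowing up a crossing subdivides its arc and does not change $m$. After finitely many such blow-ups, a given PL function of either factor is linear on the cone spanned by $w_E,w_{E'}$ at every crossing.

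Let $F,G$ be positively homogeneous functions that are linear on all these cones, and put $D_F=\sum F(w_E)E$. We claim that
\begin{equation}\label{eq:laplace}
D_F\cdot D_G=\int(FG-\dot F\dot G)\,dm,
\end{equation}
where a dot denotes the derivative with respect to arclength. Principal divisors are numerically trivial, so $(E\cdot E)w_E+\sum w_{E'}=0$, the sum being over the crossings on $E$. If $w_E\ne0$ and $e=w_E/|w_E|$, this yields
\[D_G\cdot E=\sum\big(G(w_{E'})-\langle w_{E'},e\rangle G(e)\big).\]
A term vanishes if $w_{E'}$ is a multiple of $e$. Otherwise it is $|e\wedge w_{E'}|$ times the derivative of $G$ at $e$ along the arc toward $w_{E'}$. Multiply by $F(w_E)$, sum over $E$, and integrate by parts on each arc using $\ddot G=-G$. This proves \eqref{eq:laplace}.

Write $(p,q)$ for a point moving along an arc. Let $p^\perp$ be the component of $\dot p$ orthogonal to $p$, set to zero where $p=0$, and define $q^\perp$ in the same way. Applying \eqref{eq:laplace} to the coordinates of $p$ gives $\int(|p|^2-|\dot p|^2)\,dm=0$. Therefore $F=|p|$ satisfies $\int(F^2-\dot F^2)\,dm=\int|p^\perp|^2dm$. Approximate the Euclidean norm from below by convex PL functions $\alpha_k$. Their derivatives along the arcs converge boundedly almost everywhere. Each $\alpha_k(\xi)$ is nef and at most $2A$. So \eqref{eq:laplace} gives
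\begin{equation}\label{eq:perp}
\int|p^\perp|^2\,dm\le4t\,A^2,\qquad\text{and similarly}\qquad\int|q^\perp|^2\,dm\le4t^{-1}B^2.
\end{equation}

Let $J$ be the set where $\alpha(p)\beta(q)\ne0$. For $F=\alpha(p)$ and $G=\beta(q)$, the integrand in \eqref{eq:laplace} is bounded, and it vanishes almost everywhere outside $J$. Hence $|\alpha(\xi)\cdot\beta(\eta)|\le C\,m(J)$. In view of \eqref{eq:perp}, it remains to show that $|p^\perp|^2+|q^\perp|^2\ge c$ on $J$.

The double residue of \eqref{eq:lag} at each crossing is zero, which means that $\langle p,\dot q\rangle=\langle\dot p,q\rangle$. On $J$, write $\dot p=\sigma p+p^\perp$ and $\dot q=\sigma'q+q^\perp$. Then
\[(\sigma'-\sigma)\langle p,q\rangle=\langle p^\perp,q\rangle-\langle p,q^\perp\rangle.\]
By hypothesis $|\langle p,q\rangle|\ge c|p||q|$ on $J$, so $|\sigma'-\sigma||p||q|\le C(|p^\perp|+|q^\perp|)$. We also have $|p|^2+|q|^2=1$ and $\sigma|p|^2+\sigma'|q|^2=0$. Thus
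\[1=|\dot p|^2+|\dot q|^2=(\sigma'-\sigma)^2|p|^2|q|^2+|p^\perp|^2+|q^\perp|^2\le C(|p^\perp|^2+|q^\perp|^2).\qedhere\]
\end{proof}

\subsection{Straight curves}
Along a coset of the one-parameter subgroup with direction $a$, the monomial $\eta^v$ has degree $|\langle v,a\rangle|$. The next proposition produces test curves that behave in this way in the limit.

\begin{proposition}\label{prop:straight}
Let $n=2d$, and consider a sequence of pairs $\xi,\eta\in(\KK^*)^n$ satisfying \eqref{eq:lag}. Suppose that $G=A+B$ is big and that $A^n/G^n\to0$. Then, along a subsequence, there are test curves $\Gamma$ and a fixed non-zero vector $a\in\RR^n$ such that
\[A\cdot\Gamma\to0\qquad\text{and}\qquad h(\eta^v)\cdot\Gamma\to|\langle v,a\rangle|\quad\text{for all }v\in\ZZ^n.\]
\end{proposition}

\begin{proof}
Consider intersection numbers of classes of the form $\alpha(\xi)$ and $\beta(\eta)$, divided by $G^n$. Each of them is bounded along the sequence. There are countably many, so we may assume that they all converge. We denote the limits by square brackets.

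Let $s$ be the largest integer with $[A^sG^{n-s}]>0$, and put $r=n-s$. By hypothesis $r\ge1$, and $[A^{s+1}G^{r-1}]=0$.

\begin{claim}\label{clm:kernel}
The seminorm $v\mapsto[h(\eta^v)A^sG^{r-1}]$ vanishes on a subspace $V\subset\RR^n$ of dimension at least $s$.
\end{claim}

\begin{proof}[Proof of Claim \ref{clm:kernel}]
We may assume that $s\ge1$. Consider the bilinear form $(D,D')=[DD'A^{s-1}G^{r-1}]$. It satisfies $(A,A)=0$ and $(G,G)\ge(A,G)>0$. The functionals $\alpha\mapsto(\alpha(\xi),G)$ and $\beta\mapsto(\beta(\eta),A)$ are positive. PL functions are dense among continuous functions on the unit sphere of $\RR^n$, so these functionals are given by finite measures $m_1$ and $m_2$ on that sphere.

Fix $\alpha$, and let $D=\alpha(\xi)-\kappa A$, with $\kappa\in\RR$ chosen so that $(D,G)=0$. Since $D$ is a difference of nef classes bounded by $CA$, we have $(D,D)=0$. By \eqref{eq:hodge}, the form is negative semidefinite on $G^\perp$. Hence $D$ lies in the kernel of the form. Pairing it with $\beta(\eta)$ gives
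\begin{equation}\label{eq:product}
(\alpha(\xi),\beta(\eta))=\frac1{(A,G)}\int\alpha\,dm_1\int\beta\,dm_2.
\end{equation}

Suppose that $p_0\in\supp m_1$ and $q_0\in\supp m_2$ are not orthogonal. Choose non-negative PL functions $\alpha$ and $\beta$ that are positive at $p_0$ and $q_0$ respectively, with supports narrow enough for Lemma \ref{lem:surface} to apply. Then \eqref{eq:product} is positive. On the other hand, $A$ and $G$ are base point free, so $A^{s-1}G^{r-1}$ is represented by a general smooth complete intersection surface. Apply Lemma \ref{lem:surface} to its components and pass to the limit. Since $(A,A)=0$, we get $|(\alpha(\xi),\beta(\eta))|\le Ct^{-1}(B,B)$ for every $t>0$, which is a contradiction.

Let $V$ be the span of $\supp m_1$. We have shown that $\supp m_2\subset V^\perp$, so the seminorm in the claim vanishes on $V$.

To bound the dimension, choose $I\subset\{1,\dots,n\}$ with $|I|=\dim V$ such that $V^\perp$ and the coordinate vectors $e_i$, $i\in I$, span $\RR^n$. Put $A_I=\sum_{i\in I}h(\xi_i)$. For $0\le l<s$, the seminorm $u\mapsto[h(\xi^u)A_I^lA^{s-1-l}G^r]$ is at most $(h(\xi^u),G)$, so it vanishes on $V^\perp$. It follows that $[A_I^lA^{s-l}G^r]\le C[A_I^{l+1}A^{s-1-l}G^r]$, and by induction $[A_I^sG^r]>0$. Since $h(\xi_i)^2=0$, this forces $|I|\ge s$.
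\end{proof}

We have $[A^sB^r]=[A^sG^r]>0$. After reordering, $[A^sh(\eta_1)\cdots h(\eta_r)]>0$. For $l\le r$, define the test curve
\[\Gamma_l=\frac1{G^n}\,A^s\prod_{k\le r,\ k\ne l}h(\eta_k),\]
and let $\|v\|_l$ be the limit of $h(\eta^v)\cdot\Gamma_l$. This seminorm vanishes on $V$ and on $e_k$ for $k\le r$, $k\ne l$, but not on $e_l$. Thus $e_1,\dots,e_r$ are linearly independent modulo $V$. The kernel of $\|\cdot\|_1$ therefore has dimension at least $s+r-1=n-1$, so $\|v\|_1=|\langle v,a\rangle|$ for some $a\ne0$. Finally, $A\cdot\Gamma_1\to0$ by the choice of $s$.
\end{proof}

\section{Transversality for pants decompositions}\label{sec:pants}

We now apply Proposition \ref{prop:straight} to the graph of a mapping class $\psi$. The conclusion is that the lengths of $P$ and $\psi P$ control all the twists, uniformly in $\psi$.

\begin{proposition}\label{prop:transverse}
Let $K\subset\cO_P$ be compact. There is a constant $C_K$ such that every $\psi\in\Mod(S)$ with $[\psi P],[\psi^{-1}P]\in K$ satisfies
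\begin{align}
(H+\psi H)^{2d}&\le C_K\,(\Pi+\psi\Pi)^{2d},\label{eq:vol}\\
H+\psi H&\le C_K\,(\Pi+\psi\Pi).\label{eq:control}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:siu}, the first inequality implies the second with a larger constant. Suppose that the first fails for every constant, along some sequence of mapping classes $\psi$. By Wolpert's formula,
\[\xi=(x_j,\ \psi x_j)_j\qquad\text{and}\qquad\eta=(y_j,\ 1/\psi y_j)_j\]
satisfy \eqref{eq:lag}. Here $A=\Pi+\psi\Pi$ and $G=H+\psi H$. Proposition \ref{prop:straight} gives test curves $\Gamma$ and a non-zero vector $(a,a')\in\RR^d\times\RR^d$. Replacing $(\psi,\Gamma)$ by $(\psi^{-1},\psi^{-1}\Gamma)$ if necessary, we may assume that $a\ne0$. Thus
\begin{equation}\label{eq:limits}
\Pi\cdot\Gamma\to0,\qquad\psi\Pi\cdot\Gamma\to0,\qquad h(y^v)\cdot\Gamma\to|\langle v,a\rangle|\quad(v\in\QQ^d).
\end{equation}
Renumber the curves so that $|a_1|=\max_j|a_j|$.

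Put $Q=\psi P$ and $\Theta=h(t_Q)/\ell_Q(Z_0)$. Since $t_Q=\prod(\psi x_j+1/\psi x_j)$ and $\ell_Q(Z_0)\ge c$, we have $\Theta\le C\,\psi\Pi$. Hence $\Theta\cdot\Gamma\to0$. For $b\in\QQ^d$ with $b_1=1$ and all $|b_j|\le1$, consider the nef class
\[E=\Theta+\Pi+\sum_{j\ge2}h(y_jy_1^{-b_j}).\]
Lemma \ref{lem:width}(1) gives $E\le CH$. Lemma \ref{lem:width}(2) and the compactness of $K$ give
\[E^{2d}\ge\Theta\cdot\Gamma_b\ge c\,\frac{i(Q,P_1)}{\ell_Q(Z_0)}\ge c'>0.\]
By \eqref{eq:siu}, $H\le CE$, with $C$ independent of $\psi$ and $b$. Intersecting with $\Gamma$ and using \eqref{eq:limits}, we obtain
\[|a_1|\le C\sum_{j\ge2}|a_j-b_ja_1|.\]
This is false when $b$ is close to $a/a_1$.
\end{proof}

If $\varphi$ is pseudo-Anosov, then $[\varphi^{\pm n}P]\to[\mu_\pm]\in\cO_P$. So the proposition applies to $\psi=\varphi^n$ for all large $n$, with a single constant. Since $h(t_{P_j}^2)=4h(x_j)$, formula \eqref{eq:degree} shows that $(\Pi+\psi\Pi)^{2d}=\binom{2d}{d}\Pi^d(\psi\Pi)^d$ is a fixed multiple of $\cN(P,\psi P)$. Thus \eqref{eq:vol} gives
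\begin{equation}\label{eq:middle}
\deg_k(\varphi^n)\le C\,\cN(P,\varphi^nP)\le C'\deg_d(\varphi^n)\qquad\text{for all $k$ and all large $n$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The equalities follow from \eqref{eq:middle}. Some finite sum of classes $h(t_\gamma)$ is big, so Lemma \ref{lem:width}(1) gives $\varphi^{-n}H\le C\Lambda^nH$. Lemma \ref{lem:width}(2), with $b=e_1$, gives $\deg_1(\varphi^n)\ge c\,i(\varphi^{-n}P,P_1)\ge c'\Lambda^n$ for large $n$. Hence $\delta_1=\Lambda$. Finally, $\delta_1\le\delta_d$ by maximality, and $\delta_d\le\delta_1^d$ by concavity.
\end{proof}

\section{Cohomological hyperbolicity}\label{sec:gap}

The goal of this section is to prove property (1) in Theorems \ref{thm:main} and \ref{thm:generic}. We first restate it as an inequality between divisors. Inequalities of this kind play a central role in the work of Matsuzawa--Wang \cite{MW} and Xie \cite{Xie}.

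\subsection{A criterion}

\begin{proposition}\label{prop:criterion}
For a pseudo-Anosov $\varphi$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\delta_d(\varphi)>\delta_k(\varphi)$ for all $k\ne d$.
\item[(ii)] $\varphi^m\Pi+\varphi^{-m}\Pi\ge5H$ for all large $m$.
\item[(iii)] $\varphi^mE+\varphi^{-m}E\ge4E$ for some $m\ge1$ and some big and nef class $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $H_n=\varphi^nH$. Assume (i), and let $G=H_m+H_{-m}$. Then $G^{2d}\ge\deg_d(\varphi^{2m})$, while \eqref{eq:siu3} gives
\[H\cdot H_{-m}^k\cdot H_m^{2d-1-k}\le C\deg_k(\varphi^m)\deg_{k+1}(\varphi^m).\]
As $\delta_k\delta_{k+1}<\delta_d^2$ for every $k$, the ratio $HG^{2d-1}/G^{2d}$ tends to zero. By \eqref{eq:siu}, $H\le\epsilon_mG$ with $\epsilon_m\to0$. By \eqref{eq:control} for $\varphi^{2m}$, we have $G\le C(\varphi^m\Pi+\varphi^{-m}\Pi)$. This proves (ii). Taking $E=H$ shows that (ii) implies (iii).

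Assume (iii). Since $\delta_k(\varphi^m)=\delta_k(\varphi)^m$, we may take $m=1$. For a test curve $\Gamma$, the numbers $a_j=(\varphi^jE+\varphi^{-j}E)\cdot\Gamma$ satisfy $a_1\ge2a_0\ge0$ and $a_{j+1}\ge4a_j-a_{j-1}$. By induction, $a_{j+1}\ge3a_j$ for $j\ge1$. Since $E$ and $H$ are comparable,
\[3^n\,H\cdot\Gamma\le C\,(H_n+H_{-n})\cdot\Gamma,\]
with $C$ independent of $\Gamma$. Take $\Gamma=H_{-n}^dH_n^{d-1}$. By \eqref{eq:middle}, the right side is at most $C\deg_d(\varphi^{2n})$ for large $n$. Now apply \eqref{eq:siu2} with $A=H_n$, $B=H$, $\Omega=H_n^{d-1}$ and $\Omega'=H_{-n}^d$:
\[\deg_{d+1}(\varphi^n)\deg_d(\varphi^{2n})\le(d+1)\deg_d(\varphi^n)\,(H\cdot\Gamma)\le C\,3^{-n}\deg_d(\varphi^n)\deg_d(\varphi^{2n}).\]
Thus $\delta_{d+1}\le\delta_d/3$. The same argument for $\varphi^{-1}$ gives $\delta_{d-1}\le\delta_d/3$, and (i) follows by concavity.
\end{proof}

\subsection{Twisting}
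The next proposition is property (1) in Theorem \ref{thm:generic}(a).

\begin{proposition}\label{prop:twist}
Let $K\subset\cO_P$ be compact, and let $T=T^{\mathbf n}$ with all $|n_j|\ge6C_K$. If $[\psi P],[\psi^{-1}P]\in K$ and $\varphi=T\psi$ is pseudo-Anosov, then $\varphi$ is cohomologically hyperbolic.
\end{proposition}

\begin{proof}
We have $T\Pi=\Pi$, so applying $T$ to \eqref{eq:control} gives $TH+\varphi H\le C_K(\Pi+\varphi\Pi)$. In particular, $E=\Pi+\varphi\Pi$ is big, and
\[TH\le C_K(\Pi+\varphi\Pi),\qquad H\le C_K(\varphi^{-1}\Pi+\Pi).\]
Since $Ty_j/y_j=x_j^{\pm n_j}$, we also have $6C_K\Pi\le H+TH$. Together these give $4\Pi\le\varphi\Pi+\varphi^{-1}\Pi$. Adding this inequality to its image under $\varphi$ shows that $E$ satisfies Proposition \ref{prop:criterion}(iii).
\end{proof}

\subsection{Genericity}
Cohomological hyperbolicity is unchanged by conjugation and by passing to powers. We use this to deduce the remaining cases from Proposition \ref{prop:twist}.

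\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Choose a non-empty open set $O\subset\PML(S)$ whose closure $K$ lies in $\cO_P$, and take $T$ as in Proposition \ref{prop:twist}. Let $\cU$ be the union of the $\Mod(S)$-translates of $TO\times O$. It has full measure, because $\Mod(S)$ acts ergodically on $\PML(S)\times\PML(S)$ \cite{Masur}.

After conjugating $\varphi$, we may assume that $([\mu_+],[\mu_-])\in TO\times O$. Put $\psi=T^{-1}\varphi^m$. For large $m$, both $[\psi P]=T^{-1}[\varphi^mP]$ and $[\psi^{-1}P]=[\varphi^{-m}P]$ lie in $O$. So $\varphi^m=T\psi$ is cohomologically hyperbolic.
\end{proof}

\begin{proof}[Proof of property (1) in Theorem \ref{thm:generic}(b) and (c)]
Let $w_n=g_1\cdots g_n$ be the random walk. It is pseudo-Anosov with probability tending to one \cite{Maher}. Almost surely, $w_nZ_0$ converges to a uniquely ergodic filling lamination \cite{KM}. So does $[w_nP]$, because $w_nP$ has bounded length on $w_nZ_0$. The same applies to the reflected walk, whose $n$th step has the law of $w_n^{-1}$. Given $\epsilon>0$, we can therefore find a compact $K\subset\cO_P$ that contains both $[w_nP]$ and $[w_n^{-1}P]$ with probability at least $1-\epsilon$, for all large $n$.

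Take $T$ as in Proposition \ref{prop:twist}, and choose $l$ so that $w_l=T$ with positive probability. Cut $g_1,\dots,g_n$ into $\lfloor n/l\rfloor$ blocks of length $l$ and a remainder. Call a block \emph{marked} if its product is $T$. In that case $w_n=aTb$ is conjugate to $T\psi$ with $\psi=ba$. The element $\psi$ is independent of the block and has the law of $w_{n-l}$. Call a marked block \emph{bad} if $[\psi P]$ or $[\psi^{-1}P]$ lies outside $K$.

Let $e_n$ be the expected number of marked blocks. With probability tending to one, there are more than $e_n/2$ of them. The expected number of bad blocks is at most $\epsilon e_n$, so there are more than $e_n/2$ bad blocks with probability at most $2\epsilon$. One marked block that is not bad suffices for Proposition \ref{prop:twist}. Since $\epsilon$ was arbitrary, (b) follows.

For (c), observe that $\cU$ determines an open subset of the moduli space of unit area quadratic differentials. It is invariant under the Teichm\"uller flow and has full Masur--Veech measure. The closed orbits of length at most $R$ number $(1+o(1))e^{2dR}/2dR$ \cite{EM}, and they equidistribute with respect to that measure \cite{Ham}. Hence the proportion that lies in this open set tends to one.
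\end{proof}

\section{A measure with large entropy}\label{sec:measure}

From now on, $\varphi$ is any pseudo-Anosov class satisfying (1). In this section we construct an invariant measure of entropy at least $\log\delta_d(\varphi)$. We distribute mass over orbit segments with prescribed traces at both ends. Heights show that the mass does not escape, and Yomdin's theory shows that the segments are well separated.

Fix a power $f=\varphi^m$ as in Proposition \ref{prop:criterion}(ii), and a closed embedding $\X\subset\CC^M$ defined over $\QQ$. Put $u=(t_{P_1}^2,\dots,t_{P_d}^2)$ and
\[\Phi_n=(u,u\circ f^n):\X\to\CC^{2d}.\]
By Theorem \ref{thm:all}, $\Phi_n$ is generically finite for large $n$, and its degree $N_n=\cN(P,f^nP)$ satisfies $N_n^{1/n}\to\delta_d(f)$.

\subsection{Heights}
Let $\vartheta$ be the law of $(\zeta_i+\zeta_i')_{i\le2d}$, where the $\zeta_i$ and $\zeta_i'$ are independent and uniform on the unit circle. It is absolutely continuous on $\CC^{2d}$. So $\sigma_n=N_n^{-1}\Phi_n^*\vartheta$ is a well defined probability measure on $\X$.

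\begin{lemma}\label{lem:height}
For every non-zero $F\in\QQ[\X]$ there is $C_F$ such that
\[\int\big|\log|F\circ f^j|\big|\,d\sigma_n\le C_F\qquad\text{for all large $n$ and all }0\le j\le n.\]
\end{lemma}

\begin{proof}
Let $\hgt$ denote the absolute logarithmic Weil height, and put $a(z)=\sum_i\hgt(u_i(z))$. We have $\sum h(u_i)=4\Pi$, and $f\Pi+f^{-1}\Pi-4\Pi$ is big. It remains big after subtracting a small rational multiple of the hyperplane class of $\X\subset\CC^M$. The height attached to a big divisor is bounded below on a non-empty Zariski open set \cite[Theorem B.3.2]{HS}. So there is such a set $U\subset\X$, defined over $\QQ$, with
\begin{equation}\label{eq:height}
a(fz)+a(f^{-1}z)\ge4a(z)+c\hgt(z)-C\qquad\text{for }z\in U(\overline\QQ).
\end{equation}

Fix $n$. Choose a non-empty Zariski open set $V\subset\CC^{2d}$, defined over $\QQ$, over which $\Phi_n$ is a covering of degree $N_n$. Shrink it so that $f^jz\in U$ and $F(f^jz)\ne0$ whenever $\Phi_n(z)\in V$ and $0\le j\le n$.

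Suppose that $\Phi_n(z)\in V$ and that each of its coordinates is a sum of two roots of unity. Then $a(z)$ and $a(f^nz)$ are at most $d\log2$. If $j\mapsto a(f^jz)$ attains its maximum on $[0,n]$ at an interior time, then \eqref{eq:height} bounds that maximum by $C/2$. So all the $a(f^jz)$ are uniformly bounded. By \eqref{eq:height} again, so are the $\hgt(f^jz)$ for $0<j<n$. The same holds for $j=0$ and $j=n$, since $f^{\pm1}$ are polynomial. Hence $\hgt(F(f^jz))\le C_F/2$, independently of $n$ and $j$. It follows that the average of $|\log|F\circ f^j||$ over the Galois orbit of $z$ is at most $C_F$.

Define $\vartheta_q$ in the same way as $\vartheta$, using uniform $q$th roots of unity. The measures $N_n^{-1}\Phi_n^*(\vartheta_q|_V)$ are Galois invariant and have mass at most one, so they satisfy the desired bound. As $q\to\infty$, they converge vaguely to $\sigma_n$ on $\Phi_n^{-1}(V)$. The integrand is continuous and non-negative there, so the bound passes to the limit.
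\end{proof}

\subsection{Volumes of cylinders}
Let $\BB$ be the closed unit ball of $\CC^M$. We use the following lemma of Yomdin \cite{Yomdin}, in the form given by Gromov \cite[\S3]{Gromov}.

\begin{lemma}\label{lem:yomdin}
Given $r$, $l$ and $M$, there is $C_r$ with the following property. Let $G:[0,1]^l\to\CC^M$ have derivatives of orders $1,\dots,r$ bounded by $K\ge1$. Then $G^{-1}(\BB)$ is covered by the images of at most $C_rK^{l/r}$ maps $\chi:[0,1]^l\to[0,1]^l$ such that $\chi$ and $G\circ\chi$ have derivatives of orders $1,\dots,r$ bounded by $1$, and $G\circ\chi$ takes values in $2\BB$.
\end{lemma}

Our orbits are not confined to a compact set, and we only control their size on average. Put $R(z)=\lceil\log(3+|z|)\rceil$. For an integer $A\ge1$, let
\[\X_n(A)=\Big\{z\in\X:\ |z|\le A,\ \ |f^nz|\le A,\ \ \sum_{j<n}R(f^jz)\le An\Big\}.\]
For a partition $\cP$ of $\X$, write $\cP^n=\bigvee_{j<n}f^{-j}\cP$.

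\begin{lemma}\label{lem:cylinder}
Given $A$ and $\epsilon>0$, there is $\rho>0$ with the following property. Let $\cP$ be a finite Borel partition whose atoms that meet $\rho^{-1}\BB$ have diameter at most $\rho$. Then for all large $n$ and every atom $W$ of $\cP^n$,
\[\int_{\CC^{2d}}\#\big(\Phi_n^{-1}(w)\cap W\cap\X_n(A)\big)\,dw\le e^{\epsilon n},\]
where $dw$ is Lebesgue measure.
\end{lemma}

\begin{proof}
Extend $f$ and $u$ to polynomial maps on $\CC^M$. Choose $D\ge1$ so that for all $R\ge1$, the map $f$ is bounded by $e^{DR}$ and is $e^{DR}$-Lipschitz on $3e^R\BB$. We will choose a large integer $r$, and then a large integer $k$. Put $\rho=\frac13e^{-DAk^2}$.

Cut $[0,n)$ into blocks of $k$ consecutive times, the last one possibly shorter. Given $z\in\X_n(A)$, call a block \emph{low} if the sum of $R(f^jz)$ over it is at most $Ak^2$, and \emph{high} otherwise. There are at most $n/k^2$ high blocks. Mark the first time of each low block and every time of each high block. List the marked times as $0=j_0<\dots<j_{I-1}$, so that $I\le2n/k+1$. Put $j_I=n$, $\Sigma_I=0$, and
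\[\Sigma_i=\sum_{j_i\le j<j_{i+1}}R(f^jz)\qquad(i<I).\]
The \emph{type} of $z$ is the list of the $j_i$ and $\Sigma_i$. It is determined by two subsets of $\{0,\dots,An\}$ of size $I$. So there are at most $e^{\epsilon n/4}$ types, once $k$ and then $n$ are large.

Let $W'$ be the set of points of $W\cap\X_n(A)$ of a given type, and pick $z_0\in W'$. Define closed balls $B_i\subset\CC^M$ as follows.
\begin{itemize}
\item If $j_i$ begins a low block, $B_i$ has center $f^{j_i}z_0$ and radius $\frac13e^{-D\Sigma_i}\ge\rho$.
\item If $j_i$ lies in a high block, $B_i=e^{\Sigma_i}\BB$.
\item Finally, $B_I=A\BB$.
\end{itemize}
In every case $f^{j_i}W'\subset B_i$. In the first case, this is because the atom of $\cP$ containing $f^{j_i}z_0$ has diameter at most $\rho$.

Write $tB_i$ for the concentric ball with $t$ times the radius. The set $f^{j_{i+1}-j_i}(3B_i)$ meets $B_{i+1}$, and it has diameter at most $2e^{D\Sigma_i}$. Indeed, in a low block the Lipschitz bound shows inductively that the images of $3B_i$ stay within distance $1$ of the orbit of $z_0$. In a high block we use the bound on $|f|$. Hence
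\[f^{j_{i+1}-j_i}(3B_i)\subset K_iB_{i+1},\qquad K_i=7e^{D(\Sigma_i+\Sigma_{i+1})}.\]
Rescale each $B_i$ to $\BB$. By the Cauchy estimates, the rescaled map $f^{j_{i+1}-j_i}$ has derivatives of order at most $r$ bounded on $2\BB$ by $C_rK_i$.

By resolution of singularities, $\X\cap A\BB$ is covered by the images of finitely many smooth maps from $[0,1]^{4d}$. Apply Lemma \ref{lem:yomdin} to these maps and the ball $B_0$. Then apply it to their successive images and the balls $B_1,\dots,B_I$. After enlarging $C_r$, we find that $W'$ is covered by the images of at most
\[C\,C_r^{\,I}\exp\Big(\frac{4d}{r}\cdot3DAn\Big)\]
maps $G:[0,1]^{4d}\to\CC^M$ for which $G$ and $f^n\circ G$ are bounded in $C^1$, independently of $n$. Choose $r$ so that the exponential factor is at most $e^{\epsilon n/4}$. Then choose $k$ so that $C_r^{2n/k}\le e^{\epsilon n/4}$.

The maps $\Phi_n\circ G$ are uniformly Lipschitz. By the area formula, each $G$ contributes a bounded amount to the integral. Summing over these maps and over types gives at most $Ce^{3\epsilon n/4}$.
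\end{proof}

\subsection{The measure}

\begin{proposition}\label{prop:measure}
There is a $\varphi$-invariant probability measure on $\X$ of entropy at least $\log\delta_d(\varphi)$ for which $\log|F|$ is integrable for every non-zero $F\in\QQ[\X]$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:height}, applied to the coordinate functions, bounds $\int R\circ f^j\,d\sigma_n$ uniformly for $0\le j\le n$. Let $\X_n'$ be the set of $z\in\X_n(A)$ at which the density of $\vartheta$ at $\Phi_n(z)$ is at most $A$. By Markov's inequality, we can choose $A$ so that $\sigma_n(\X_n')\ge\frac12$ for all large $n$. Let $\sigma_n'$ be the normalized restriction of $\sigma_n$ to $\X_n'$.

The measures $\frac1n\sum_{j<n}f^j_*\sigma_n'$ are tight. Any limit $\nu_0$ is an $f$-invariant probability measure, and $\int|\log|F||\,d\nu_0\le2C_F$ by lower semicontinuity.

Given $\epsilon>0$, choose $\cP$ as in Lemma \ref{lem:cylinder}, with boundaries of $\nu_0$-measure zero. For large $n$, every atom of $\cP^n$ has $\sigma_n'$-measure at most $2Ae^{\epsilon n}/N_n$. Misiurewicz's argument \cite[proof of Theorem 8.6]{Walters} now bounds the entropy of $\nu_0$ from below by
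\[\liminf_{n\to\infty}\ -\frac1n\sum_{W\in\cP^n}\sigma_n'(W)\log\sigma_n'(W)\ \ge\ \log\delta_d(f)-\epsilon.\]
Thus $\nu_0$ has entropy at least $m\log\delta_d(\varphi)$ for $f$. The measure $\frac1m\sum_{i<m}\varphi^i_*\nu_0$ has the required properties.
\end{proof}

\section{Hyperbolicity and periodic points}\label{sec:periodic}

To finish, we combine Proposition \ref{prop:measure} with general results on rational maps. Let $Y$ be a smooth projective compactification of $\X^\circ$ defined over $\QQ$, equipped with a K\"ahler metric. The indeterminacy and critical sets of $\varphi$ on $Y$ lie in $\partial=Y\setminus\X^\circ$. We state the results we need only for this map.

\begin{theorem}\label{thm:known}
Let $\nu$ be an ergodic $\varphi$-invariant probability measure on $\X^\circ$, with entropy $h_\nu$.
\begin{enumerate}
\item[(a)] (\cite{DS}, see also \cite{Guedj}.) We have $h_\nu\le\log\max_k\delta_k$.
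\item[(b)] (\cite{DNT}.) The number of isolated fixed points of $\varphi^n$ in $\X^\circ$ is at most $(\max_k\delta_k+o(1))^n$.
\end{enumerate}
Suppose in addition that $\log\dist(\cdot,\partial)\in L^1(\nu)$.
\begin{enumerate}
\item[(c)] (\cite{DT}.) If $\delta_d$ is strictly the largest dynamical degree and $h_\nu>\log\max(\delta_{d-1},\delta_{d+1})$, then $\nu$ has $d$ positive and $d$ negative Lyapunov exponents.
\item[(d)] (Katok's closing lemma \cite{Katok}, for meromorphic maps \cite{DN}.) If $\nu$ has no zero exponent, then $\X^\circ$ is, up to a null set, a countable union of compact sets $L$ with the following property. For every $\epsilon>0$ there is $\epsilon'>0$ such that if $z$ and $\varphi^nz$ lie in $L$ and are $\epsilon'$-close, then some saddle $z'=\varphi^nz'$ satisfies $\dist(\varphi^jz,\varphi^jz')<\epsilon$ for $0\le j\le n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:generic}]
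Property (1) was proved in \S\ref{sec:gap}, so it remains to deduce (2) and (3).

Consider the ergodic decomposition of the measure from Proposition \ref{prop:measure}. Since $\QQ[\X]$ is countable, almost every component integrates $\log|F|$ for all non-zero $F\in\QQ[\X]$. Such a component gives no mass to proper subvarieties defined over $\overline\QQ$, and in particular it lives on $\X^\circ$. Entropy is the average of the entropies of the components. By Theorem \ref{thm:known}(a), almost every component therefore has entropy exactly $\log\delta_d$, which is maximal. Let $\nu$ be one of them.

Embed $Y$ in projective space over $\QQ$, with homogeneous coordinates $z_i$. Take a form $G$ of some degree $e$, with rational coefficients, that vanishes on $\partial$ but not on $Y$. Then $\dist(\cdot,\partial)\ge c\min_i|G/z_i^e|$. Each non-zero rational function over $\QQ$ is a ratio of elements of $\QQ[\X]$, so $\log\dist(\cdot,\partial)\in L^1(\nu)$. Theorem \ref{thm:known}(c) now completes the proof of (2).

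By Theorem \ref{thm:known}(d) and Poincar\'e recurrence, $\supp\nu$ lies in the closure of the set of saddles. Saddles are isolated solutions of equations over $\QQ$, so their Zariski closure is defined over $\overline\QQ$. It has full $\nu$-measure, so it is all of $\X$.

The upper bound on $s_n$ is Theorem \ref{thm:known}(b). For the lower bound we follow Katok. Fix $h<h_\nu$. By the lower bound for local entropy \cite{BK}, whose proof does not use compactness, there is $\epsilon>0$ with the following property. Given $c>0$, for all large $n$, every set of $\nu$-measure at least $c$ contains $e^{hn}$ points whose orbits of length $n$ are $2\epsilon$-separated. Choose $L$ of positive measure and $\epsilon'$ as in (d), and a subset $L'\subset L$ of positive measure and diameter less than $\epsilon'$. For infinitely many $n$, the set $L'\cap\varphi^{-n}L'$ has measure at least $\nu(L')^2/2$. Closing up separated orbits that start in this set gives $s_n\ge e^{hn}$. This proves (3).
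\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:covers}]
A Zariski dense subgroup of $\PSL_2\CC$ has trivial centralizer. So each fixed point of $\varphi^n$ in $\X^\circ$ extends uniquely to a representation $\rho$ of $\pi_1(M_n)$. Since $H^0(S;\Ad\rho)=0$, the Wang sequence identifies $H^1(M_n;\Ad\rho)$ with the kernel of $d\varphi^n-1$ on $H^1(S;\Ad\rho)$. Thus $r_n$ lies between $s_n$ and the number of isolated fixed points of $\varphi^n$. Now use property (3) and Theorem \ref{thm:known}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
The measure $\nu$ has no atoms, so in either case $W$ contains infinitely many saddles by property (3). Suppose that $\varphi^k$, with $k\ne0$, is the time one map of a continuous flow on $W$. A saddle $z\in W$ of period $n$ is isolated among the fixed points of $\varphi^{kn}$. The flow commutes with $\varphi^{kn}$, so it must fix $z$. Hence $z$ is an isolated fixed point of $\varphi^k$. But the fixed set of $\varphi^k$ is algebraic and has only finitely many isolated points.
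\end{proof}

\end{document}
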